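\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Alphatheorem}{Theorem}
\renewcommand{\theAlphatheorem}{\Alph{Alphatheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dH}{d_{\mathbb{H}}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Jac}{\operatorname{Jac}}

\title[General convex surfaces in Lorentzian space-forms]{Realisation and rigidity of general convex surfaces in Lorentzian space-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed surface of genus $>1$ and $K\in\{-1,0,1\}$. We prove that a length metric on $S$ is induced on a convex Fuchsian surface of the Lorentzian space-form of curvature $K$ if and only if it has curvature $\leq K$ in the sense of Alexandrov and, when $K=1$, its contractible closed geodesics are longer than $2\pi$. The surface is unique. No regularity is assumed, so this contains the polyhedral theorem of Fillastre and the smooth theorem of Labourie--Schlenker.

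Uniqueness comes from a Schwarz lemma which involves no group. In anti-de Sitter space the group can be removed from the existence statement too: every $\CAT(-1)$ plane is isometric to a unique convex surface spanning the boundary of a space-like plane.
\end{abstract}

\maketitle

\section{Definitions and statements}

Subsection~\ref{ss:known} fixes the vocabulary and reviews earlier work. The new results are in Subsections~\ref{ss:main}, \ref{ss:nogroup} and \ref{ss:dual}, and carry letters.

\subsection{Metrics of curvature bounded above and convex surfaces.}\label{ss:known}

Throughout, $K\in\{-1,0,1\}$ and $S$ is a closed oriented surface of genus $>1$. A \emph{metric} on $S$ is a length distance inducing its topology. It has \emph{curvature $\leq K$} if it is locally $\CAT(K)$. It is \emph{large} if its contractible closed (local) geodesics have length $>2\pi$.

Let $M_K^-$ be anti-de Sitter, Minkowski or de Sitter space of dimension $3$, for $K=-1,0,1$ respectively. Fix $c_K\in M_K^-$. Let $\Omega_K$ be the open future cone of $c_K$; for $K=-1$ we keep only the points at time distance $\leq\pi/2$ from $c_K$.

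In this paper a \emph{convex surface} is a subset $\Sigma\subset\Omega_K$ which meets each future time-like ray from $c_K$ once, and which has at each point a support plane with $c_K$ strictly on the other side. For $K=0$ we also ask that $\Sigma$ be asymptotic to the light-cone: the future of any point of $\Omega_0$ meets $\Sigma$ in a bounded set. The support planes are then space-like (Subsection~\ref{ss:coord}). The \emph{induced metric} is the infimum of the lengths of Lipschitz curves in $\Sigma$, and $\Sigma$ is \emph{complete} if this metric is.

A \emph{Fuchsian group} is a discrete torsion-free cocompact subgroup $\Gamma$ of $\mathrm{SO}_0(2,1)$, the identity component of the stabiliser of $c_K$. A convex surface invariant under $\Gamma$ is called \emph{Fuchsian}; for such a surface the asymptotic condition and completeness are automatic. It \emph{realises} a metric $d$ on $S$ if $\Sigma/\Gamma$ is isometric to $(S,d)$.

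\begin{theorem}[Labourie--Schlenker \cite{LS}]\label{thm:LS}
A smooth metric on $S$ of curvature $<K$, large if $K=1$, is realised by a smooth convex Fuchsian surface of $M_K^-$, unique among smooth ones.
\end{theorem}

\begin{theorem}[Fillastre \cite{Fil}; for $K=1$ also Schlenker \cite{SchP}]\label{thm:Fil}
A metric on $S$ of constant curvature $K$ with cone points of angles $>2\pi$, large if $K=1$, is realised by a convex Fuchsian polyhedron of $M_K^-$, unique among polyhedra.
\end{theorem}

For arbitrary metrics of curvature $\leq K$, existence was proved by Fillastre--Slutskiy \cite{FS} for $K=0$ and by Labeni \cite{Lab} for $K=-1$. The case $K=1$ is left open in \cite{Lab}. Uniqueness is left open in \cite{FS} (see also the discussion in \cite{FP}), and to our knowledge it was not known for any $K$. Its Riemannian counterparts are Pogorelov's rigidity theorem for convex bodies \cite{Pog} and Prosanov's theorem for Fuchsian hyperbolic manifolds \cite{PrF}.

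\subsection{Fuchsian surfaces.}\label{ss:main}

\begin{Alphatheorem}\label{thm:A}
A metric $d$ on $S$ is realised by a convex Fuchsian surface of $M_K^-$ if and only if it has curvature $\leq K$ and, when $K=1$, is large. The pair $(\Sigma,\Gamma)$ is then unique up to a global isometry.
\end{Alphatheorem}

In particular a convex Fuchsian surface whose metric is as in Theorem~\ref{thm:LS} is smooth, and one whose metric is as in Theorem~\ref{thm:Fil} is a polyhedron. By Proposition~\ref{prop:proper}, the realisation depends continuously on $d$ for uniform convergence.

\subsection{Surfaces without a group.}\label{ss:nogroup}

\begin{Alphatheorem}\label{thm:B}
Every isometry between the induced metrics of two complete convex surfaces of $\Omega_K$ is the restriction of an isometry of $M_K^-$ fixing $c_K$.
\end{Alphatheorem}

So the uniqueness in Theorem~\ref{thm:A} holds even among surfaces which are not assumed to be invariant. Some condition at infinity, such as the one in our definition, is needed: Minkowski space contains non-congruent convex copies of $\HH^2$ \cite{HN}.

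The convex surfaces of $\Omega_{-1}$ all span the circle at infinity of the plane dual to $c_{-1}$. The complete ones admit a full intrinsic description.

\begin{Alphatheorem}\label{thm:C}
A metric space is isometric to a complete convex surface of $\Omega_{-1}$ if and only if it is a complete $\CAT(-1)$ space homeomorphic to $\R^2$. The surface is unique up to a global isometry.
\end{Alphatheorem}

The analogous existence statement fails for $K=0$. If the Euclidean plane were realised, Theorem~\ref{thm:B} would embed its translation group continuously in $\mathrm{SO}_0(2,1)$.

\subsection{Outline of the proof --- organisation of the paper.}

In suitable coordinates the metric $g$ of a convex surface and the hyperbolic metric $h$ of the space of rays are related by $g=w(t)^{-2}(h-dt^2)$. We read this relation as $h=dt^2+w(t)^2g$. The surface then becomes the boundary of a convex set in a $\CAT(-1)$ warped product which depends only on $g$, and this boundary is intrinsically hyperbolic (Section~\ref{sec:back}). Two realisations of one metric give two convex sets in the same space. In Section~\ref{sec:rig} we compare them using nearest point projections and a degree count in the isometry group of $\HH^2$. Only first derivatives occur there, which is why no regularity is needed. Section~\ref{sec:real} proves the existence statements by approximation, using a compactness result established in Section~\ref{sec:proper}.

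Several ideas are borrowed. Fixing the metric and treating the heights as unknowns goes back to Volkov, and is used for Fuchsian surfaces in \cite{Bru,PrF}. Shrinking a domain to obtain a barrier is Ahlfors' device \cite{Ahl}. Our degree count is in the spirit of the fixed point index of He--Schramm \cite{HS}, and the map it is applied to is the one by which contracting maps of $\HH^2$ give fibrations of $\mathrm{PSL}(2,\R)$, see \cite{GK}. Schwarz lemmas for convex hulls of ideal sets in $\HH^3$ appear in \cite{LLR,Zhao}. The approximation scheme is that of \cite{FS,Lab}. The role of the length $2\pi$ in degenerations was discovered by Rivin--Hodgson \cite{RH}.

We do not treat non-Fuchsian holonomy, for which see \cite{FP,PrA} (polyhedral case) and \cite{PSS} (smooth case), nor surfaces of genus $0$ or $1$ in de Sitter space.

\subsection{Dual statement.}\label{ss:dual}

A \emph{Fuchsian manifold with convex boundary} is a compact quotient $B/\Gamma$, where $B\subset\HH^3$ is a closed convex set, symmetric about a plane contained in its interior, and $\Gamma$ is a Fuchsian group preserving this plane and $B$. The outward unit normals of the support planes of one component of $\partial B$ form a convex Fuchsian surface of $\Omega_1$. By polarity each such surface arises from exactly one $B$, whose upper half is the intersection of $\HH^3$ with the cone $C(\Sigma)$ of Subsection~\ref{ss:curv}. The metric which the surface realises is the \emph{dual metric}. Thus the case $K=1$ of Theorem~\ref{thm:A} reads as follows.

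\begin{Alphatheorem}
Every large metric of curvature $\leq1$ on $S$ is the dual metric of a unique Fuchsian manifold with convex boundary, and all dual metrics are of this kind.
\end{Alphatheorem}

For smooth and for strictly polyhedral boundaries this is known for general manifolds \cite{SchC,PrD}.

\subsection{Conventions.}\label{ss:conv}

Geodesics have unit speed, and differential inequalities along them hold in the sense of distributions. We use the basic theory of $\CAT(K)$ spaces \cite{BH} freely, in particular the following fact \cite[II.4.16]{BH}: a proper cocompact geodesic space of curvature $\leq1$ is $\CAT(1)$ unless it contains an isometrically embedded circle of length $<2\pi$. Hence the universal cover of a large metric of curvature $\leq 1$ is $\CAT(1)$.

\section{Backgrounds}\label{sec:back}

\subsection{Coordinates.}\label{ss:coord}

Let $\HH^2\subset\R^{2,1}$ be the future unit hyperboloid, with metric $h$, distance $\dH$ and a base point $e$. We take $M_0^-=\R^{2,1}$ and $c_0=0$. For $K=\pm1$, $M_K^-$ is the quadric $\la X,X\ra=K$ in the orthogonal sum $\R c_K\oplus\R^{2,1}$, where $\la c_K,c_K\ra=K$. Set
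\[
\begin{array}{c|cccc}
K& J_K& f(t)& w(t)& \mu(t)\\ \hline
-1&[0,\infty)&\sinh t&\cosh t&1-\tanh t\\
0&\R&e^t&e^t&\tfrac12e^{-2t}\\
1&(0,\infty)&\cosh t&\sinh t&\coth t-1
\end{array}
\]
and $\mu(\infty)=0$. Note that $w=f'$, $w^2=f^2-K$, and $\mu$ is decreasing. The map
\[
X(x,t)=\frac{f(t)c_K+x}{w(t)},\qquad (x,t)\in\HH^2\times J_K,
\]
parametrises $\Omega_K$, and the metric is $w(t)^{-2}(h-dt^2)$. The coordinate $t$ decreases towards the future, and $X(x,t)\to c_K$ as $t\to\infty$. For $a\in M_K^-$ put $m_a(X)=-\frac12\la X-a,X-a\ra$. A direct computation gives $m_{c_K}=\mu(t)$ and, for $a=X(x_a,t_a)$,
\begin{equation}\label{eq:m}
m_a(X(x,t))=\frac{\cosh(t-t_a)-\cosh \dH(x,x_a)}{w(t)w(t_a)}.
\end{equation}

For $y\in\R^{2,1}$ let $\ell_y(x)=-\la x,y\ra$, $|y|^2=-\la y,y\ra$ and $n_y=y+Kc_K$. Then
\begin{equation}\label{eq:plane}
\la X(x,t)-c_K,n_y\ra+1=\frac{f(t)-\ell_y(x)}{w(t)}.
\end{equation}
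So the planes missing $c_K$ are the sets $\{f(t)=\ell_y(x)\}$, with normal $n_y$. A convex surface is therefore the graph of a function $\tau:\HH^2\to J_K$ such that
\begin{itemize}
\item[(i)] for each $x_0$ there is $y$ with $f\circ\tau\leq\ell_y$ on $\HH^2$ and equality at $x_0$;
\item[(ii)] $\tau(x)+\dH(e,x)\to\infty$ as $x\to\infty$ (which is automatic for $K=\pm1$).
\end{itemize}
We denote by $p:\Sigma\to\HH^2$ the projection, and also regard $\tau$ as a function on $\Sigma$.

A vector $y$ as in (i) is future causal or zero, and $|y|=\inf\ell_y\geq\inf f\circ\tau$. Moreover $|y|^2>K$. This is clear for $K=-1$, follows from (ii) for $K=0$, and follows from $\ell_y>1$ for $K=1$. So the support plane is space-like. It is the graph of a function $\tau_y\geq\tau$, whose \emph{slope} is given by
\begin{equation}\label{eq:slope}
|\nabla\tau_y|^2=\frac{\ell_y^2-|y|^2}{\ell_y^2-K}<1 .
\end{equation}
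Hence $\tau=\min\tau_y$ is $1$-Lipschitz. For a Lipschitz curve $c$ in $\Sigma$, almost everywhere
\begin{equation}\label{eq:speed}
|(p\circ c)'|^2=w(\tau\circ c)^2\,|c'|^2+(\tau\circ c)'^2 .
\end{equation}

\subsection{Lengths.}

We write $\Sigma_n\to\Sigma$ if $\tau_n\to\tau$ locally uniformly. In that case, vectors $y_n$ supporting $\Sigma_n$ over points $x_n\to x$ are bounded, and their limits support $\Sigma$ over $x$. So over a compact set the slopes are bounded away from $1$. The lengths $L_n(c)$ and $L(c)$ of the lifts of a curve $c\subset\HH^2$ to $\Sigma_n$ and $\Sigma$ are there uniformly comparable with its hyperbolic length. We regard the induced metrics as distances on $\HH^2$. For Fuchsian surfaces with $K\leq0$, compare the next lemma with \cite{FS,Lab}.

\begin{lemma}\label{lem:length}
Let $\Sigma_n\to\Sigma$, and let $c_n\to c$ be uniformly Lipschitz curves $[0,1]\to\HH^2$.
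\begin{itemize}
\item[1)] $L(c)\leq\liminf L_n(c_n)$ and $L(c)=\lim L_n(c)$.
\item[2)] $L(c)$ is the length of $c$ for the induced distance.
\item[3)] If $\Sigma$ is complete, the induced distances converge locally uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X_n,X$ be the lifts. Where the derivative exists, $X'(s)$ is tangent to every support plane at $X(s)$, since $\la X(\cdot),n_y\ra$ is maximal at $s$. The same holds for $X_n$. Let $E=X'/|X'|$, with $E=0$ where $X'=0$; this is a bounded function. For almost every $s$, any limit of support planes of $\Sigma_n$ at $X_n(s)$ is tangent to $E(s)$. The Cauchy--Schwarz inequality in these space-like planes gives $\la X_n'(s),E(s)\ra\leq|X_n'(s)|+o(1)$. As $X_n'\to X'$ weakly and everything is bounded,
\[
L(c)=\int\la X',E\ra=\lim\int\la X_n',E\ra\leq\liminf L_n(c_n).
\]
If $c_n=c$, a limit point of $X_n'(s)$ projects to $c'(s)$ and is tangent to a support plane at $X(s)$. So it equals $X'(s)$, and 1) follows by dominated convergence.

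Taking $\Sigma_n=\Sigma$ shows that $L$ is lower semicontinuous, which implies 2) \cite[2.4.3]{BBI}.

By 1), $\limsup d_{\Sigma_n}\leq d_\Sigma$. Suppose that curves from $x$ to $x'$ have $L_n$-length $\leq d_\Sigma(x,x')-\epsilon$ for infinitely many $n$. Stop them if they leave the $d_\Sigma$-ball of centre $x$ and radius $d_\Sigma(x,x')+1$, which is compact. Reparametrised, they subconverge, and the limit contradicts 1). Equicontinuity makes the convergence locally uniform.
\end{proof}

\begin{lemma}\label{lem:smooth}
Every convex surface is a limit of smooth convex Fuchsian surfaces.
\end{lemma}

\begin{proof}
Write $f\circ\tau=\inf_j\ell_{y_j}$ with $y_j$ future time-like and $|y_j|^2>K$ (add small multiples of $e$ to support vectors). By Dini's theorem, $\min_{j\leq k}\ell_{y_j}\to f\circ\tau$ locally uniformly. Surface groups are residually finite, so we can choose a Fuchsian group $\Gamma$ whose injectivity radius at $e$ is so big that $\min_{\gamma\in\Gamma,\,j\leq k}\ell_{\gamma y_j}=\min_{j\leq k}\ell_{y_j}$ on the ball $B(e,k)$. As $q\to\infty$, this invariant minimum is the uniform limit of
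\[
\Big(\sum_{\gamma\in\Gamma}\sum_{j\leq k}\ell_{\gamma y_j}^{-q}\Big)^{-1/q}.
\]
For $q>1$ this function is smooth and invariant. It is the restriction of a concave $1$-homogeneous function on the future cone, so it satisfies (i). For $K=1$ and $q$ big it is $>1$.
\end{proof}

\subsection{Curvature and geodesics.}\label{ss:curv}

For $K=1$, consider the closed convex cone
\[
C(\Sigma)=\{\alpha c_1+y:\ \alpha\geq0,\ \ell_y\geq\alpha\, f\circ\tau \text{ on }\HH^2\}.
\]
It contains the normals $n_y$ of the support planes. Its non-zero elements are future causal, and time-like if $\alpha>0$. Also $\la X,z\ra\leq0$ for $X\in\Sigma$ and $z\in C(\Sigma)$.

\begin{lemma}\label{lem:wirt}
Let $K=1$ and let $X:\R/l\mathbb{Z}\to\Sigma$ be a curve of unit speed such that $\int(\phi''+\phi)X\in C(\Sigma)$ for all smooth $\phi\geq0$. Then $l>2\pi$.
\end{lemma}

\begin{proof}
The vector $V=\int X$ lies in $C(\Sigma)$ and has a positive $c_1$-component, so it is future time-like. Write $X=\psi\,V/|V|+\xi$ with $\xi$ in the Euclidean space $V^\perp$. Then $\psi\geq0$, $\int\psi=|V|>0$, $\int\xi=0$, and $\nu=\psi''+\psi$ is a non-negative measure. Moreover $|\xi|^2=1+\psi^2$ and $|\xi'|^2=1+\psi'^2$. Wirtinger's inequality for $\xi$ gives
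\[
\Big(\frac{2\pi}{l}\Big)^2\Big(l+\int\psi^2\Big)\leq l+\int\psi'^2=l+\int\psi^2-\int\psi\,d\nu .
\]
Suppose $l\leq2\pi$. Then $l=2\pi$, $\psi$ vanishes on the support of $\nu$, and $\xi(s+\pi)=-\xi(s)$ by the equality case. As $\nu$ has mass $|V|>0$, $\psi$ has zeros. On a component of $\{\psi>0\}$ we have $\psi''+\psi=0$, so the component has length $\pi$, and $X$ takes opposite values at its ends. This is impossible since $\la X,c_1\ra>0$ on $\Omega_1$.
\end{proof}

A point $a=X(x_a,t_a)$ is \emph{below} $\Sigma$ if $t_a>\tau(x_a)$. By \eqref{eq:m}, and since $\tau$ is $1$-Lipschitz, the part of $\Sigma$ where $m_a>0$ is then
\begin{equation}\label{eq:cap}
D_a=\{\tau+\dH(\cdot,x_a)<t_a\}.
\end{equation}
We call it the \emph{cap} of $a$. It is the intersection of $\Sigma$ with the future cone of $a$, and it is relatively compact by (ii).

\begin{proposition}\label{prop:cat}
Let $\Sigma$ be a complete convex surface.
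\begin{itemize}
\item[1)] $\Sigma$ is $\CAT(K)$. If $K=1$, it has no closed geodesic of length $\leq2\pi$.
\item[2)] If $a=c_K$ or $a$ is below $\Sigma$, then along geodesics of $\Sigma$ the function $M=\max(m_a,0)$ satisfies
\begin{equation}\label{eq:sub}
M''+KM+1\geq0.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $\Sigma$ is smooth and Fuchsian. By the Gauss equation its curvature is $\leq K$. A geodesic satisfies $X''+KX=\kappa\, n_y$, where $y$ supports $\Sigma$ at $X$ and $\kappa\geq0$. So 1) follows from the Cartan--Hadamard theorem if $K\leq0$, and from Lemma~\ref{lem:wirt} and Subsection~\ref{ss:conv} if $K=1$. Differentiating twice,
\[
m_a''+Km_a+1=\kappa\,\la a-X,n_y\ra .
\]
For $a=c_K$ the last scalar product equals $1$, by \eqref{eq:plane}. If $a$ is below $\Sigma$ and $X\in D_a$, then $\tau_y(x_a)\leq\tau(X)+\dH(p(X),x_a)<t_a$, and the scalar product is positive by \eqref{eq:plane}. So \eqref{eq:sub} holds where $M>0$. At a zero, $M$ is supported from below by the constant $0$, which satisfies \eqref{eq:sub}. This proves 2).

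In general, approximate $\Sigma$ using Lemma~\ref{lem:smooth}. By Lemma~\ref{lem:length}, $\Sigma$ is a limit of $\CAT(K)$ spaces, hence is $\CAT(K)$. Its short geodesics are unique, so they are limits of geodesics of the approximations. Inequality \eqref{eq:sub} passes to the limit. For $K=1$ so does the condition $\int(\phi''+\phi)X\in C(\Sigma)$ for $\phi\geq0$ of small support. A partition of unity then lets us apply Lemma~\ref{lem:wirt} to closed geodesics.
\end{proof}

\subsection{The warped product.}\label{ss:warp}

Let $Y$ be a complete $\CAT(K)$ space. Let $Z$ be the warped product with metric $dt^2+w(t)^2d_Y^2$, where $t\in\R$ if $K\leq0$. For $K=1$, $t\geq0$ and $\{t=0\}$ is collapsed to an apex. Then $Z$ is a complete $\CAT(-1)$ space \cite{AB}. The strip over a geodesic $[q,q']$ of $Y$ (of length $<\pi$ if $K=1$) is convex in $Z$ and isometric to a convex domain of $\HH^2$. If $K=1$ and $d_Y(q,q')\geq\pi$, geodesics from $(q,t)$ to $(q',t')$ pass through the apex.

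The nearest point projection onto a closed convex set $A\subset Z$ is $1$-Lipschitz. It multiplies the length of a curve at distance $\geq\delta$ from $A$ by at most $1/\cosh\delta$. Indeed, if two such points are at distance $s$ and their projections are at distance $s'$, then Reshetnyak's majorisation of the resulting quadrilateral gives $\cosh s-1\geq\cosh^2\delta\,(\cosh s'-1)$.

\begin{lemma}\label{lem:convex}
Let $\theta:Y\to J_K\cup\{\infty\}$ be continuous, with $\mu\circ\theta$ satisfying \eqref{eq:sub} along geodesics. Then $A=\{(q,t):t\leq\theta(q)\}$ is closed and convex in $Z$. The projection onto $A$ sends $\{t\geq\theta\}$ into the graph of $\theta$.
\end{lemma}

\begin{proof}
In a strip with metric $dt^2+w(t)^2ds^2$, the non-vertical geodesics are the graphs on which $\mu(t(s))$ solves $u''+Ku+1=0$. This is the equation of a line of $\HH^2$ in Fermi, horocyclic and polar coordinates, for $K=-1,0,1$. If such a solution is $\geq\mu\circ\theta$ at both ends of the strip, then it is so in between, by \eqref{eq:sub}. Geodesics through the apex consist of vertical segments. So $A$ is convex. The projection of an exterior point is not interior to $A$. It is not the apex either, since $(q,\theta(q))$ is closer.
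\end{proof}

For $Y=\Sigma$ a complete convex surface, the lemma applies to $\theta=\tau$. By \eqref{eq:speed}, $p$ identifies the graph of $\tau$ in $Z$ with $\HH^2$ and preserves the lengths of curves.

\section{Rigidity}\label{sec:rig}

\subsection{Caps.}

Let $a$ be below a convex surface $\Sigma$. A time orientation preserving isometry sending $a$ to $c_K$ sends $D_a$ into $\Omega_K$; for $K=-1$, note that $m_a<1$ by \eqref{eq:m}. Let $(p_a,\tau_a):D_a\to\HH^2\times J_K$ be the resulting coordinates. Then $\mu\circ\tau_a=m_a$, so $\tau_a\to\infty$ at $\partial D_a$. Formula \eqref{eq:speed} holds for $(p_a,\tau_a)$.

\begin{lemma}\label{lem:cap}
The map $p_a:D_a\to\HH^2$ is a locally bi-Lipschitz homeomorphism.
\end{lemma}

\begin{proof}
As $\tau$ is $1$-Lipschitz, \eqref{eq:m} gives $m_X(X')\leq0$ for $X,X'\in\Sigma$. Reading this in the new coordinates gives $|\tau_a(X)-\tau_a(X')|\leq\dH(p_aX,p_aX')$. So $p_a$ is injective, with locally Lipschitz inverse. It is proper, since a sequence tending to $\partial D_a$ with $p_a$ bounded would converge to $a\notin\Sigma$. By invariance of domain it is onto.
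\end{proof}

\subsection{A Schwarz lemma.}

\begin{Alphatheorem}\label{thm:schwarz}
Let $\Sigma_1,\Sigma_2$ be complete convex surfaces of $\Omega_K$, and let $D\subset\Sigma_1$ be the cap of a point $a$ below $\Sigma_1$. Let $\varphi$ be a locally isometric embedding of a neighbourhood of $\overline D$ into $\Sigma_2$. Then $\tau_2\circ\varphi\leq\tau_a$ on $D$. In other words, $\varphi(X)$ is at least as far from $c_K$ as $X$ is from $a$.
\end{Alphatheorem}

\begin{proof}
Let $Y=\Sigma_2$, identify $D$ with $\varphi(D)$, and let $Z$ be the warped product over $Y$. Set $\theta_1=\tau_a$ on $D$, $\theta_1=\infty$ on $Y\setminus D$, and $\theta_2=\tau_2$. Inequality \eqref{eq:sub} is local. So by Proposition~\ref{prop:cat} and Lemma~\ref{lem:convex}, both sets $A_i=\{t\leq\theta_i\}$ are closed and convex in $Z$.

Let $P_1=p_a:D\to\HH^2$ and $P_2=p:Y\to\HH^2$. We give $D$ the smooth structure and orientation defined by $P_1$. After composing with a reflection, $P_2$ preserves the orientation on $D$. The Jacobians of $P_1$ and $P_2$ are then positive almost everywhere.

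For $q\in D$, project the point $\hat q=(q,\max(\theta_1(q),\theta_2(q)))$ onto $A_i$. The result lies on the graph of $\theta_i$, which $P_i$ identifies with $\HH^2$ preserving lengths. This defines locally Lipschitz maps
\[
F_1,F_2:D\to\HH^2 .
\]

\medskip
\emph{Step 1: infinitesimal comparison.} On the open set $\{\theta_1>\theta_2\}$ we have $F_1=P_1$. There $F_2\circ P_1^{-1}$ is locally a strict contraction, since $\hat q$ is on the graph of $\theta_1$ and at positive distance from $A_2$. Symmetrically, on $\{\theta_2>\theta_1\}$ we have $F_2=P_2$, and $F_1\circ P_2^{-1}$ is locally a strict contraction.

On $\{\theta_1=\theta_2\}$ we have $F_i=P_i$, and so almost everywhere $dF_i=dP_i$ and $d\theta_1=d\theta_2$. Apply \eqref{eq:speed} for $P_1$ and $P_2$ along coordinate lines in three directions. It shows that $dF_2\circ dF_1^{-1}$ is a direct linear isometry almost everywhere on this set.

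For a $2\times2$ matrix $N$, we have $\det(I-N)>0$ if $\|N\|<1$, and also if $N$ is a non-trivial rotation. Factoring out $dF_1$ or $dF_2$, we conclude that for almost every $q\in D$,
\begin{equation}\label{eq:pos}
\det(dF_1-R\circ dF_2)>0
\end{equation}
for all direct linear isometries $R:T_{F_2q}\HH^2\to T_{F_1q}\HH^2$, with at most one exception.

\medskip
\emph{Step 2: behaviour at infinity.} The function $\theta_2$ is bounded on the $1$-neighbourhood of $D$, and $\theta_1\to\infty$ at $\partial D$. So outside a compact subset of $D$ we have $F_1=P_1$, and $\hat q$ is at distance $\geq2$ from $A_2$. There $F_2\circ P_1^{-1}$ is locally $\frac12$-Lipschitz. Hence, for some constant $C$,
\begin{equation}\label{eq:half}
\dH(e,F_2q)\leq\tfrac12\,\dH(e,P_1q)+C\qquad\text{for all }q\in D.
\end{equation}

\medskip
\emph{Step 3: a map of degree one.} Let $G=\mathrm{SO}_0(2,1)$. Let $s(x)\in G$ be the transvection taking $e$ to $x$, and $r_\vartheta$ the rotation of angle $\vartheta$ about $e$. Define
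\[
\Theta:D\times\mathbb{S}^1\to G,\qquad\Theta(q,\vartheta)=s(F_1q)\,r_\vartheta\,s(F_2q)^{-1}.
\]
Thus $\Theta(\{q\}\times\mathbb{S}^1)$ is the set of all $g\in G$ with $gF_2q=F_1q$.

Differentiate this relation at $g=\Theta(q,\vartheta)$. The Killing field $d\Theta(v)\,g^{-1}$ takes the value $dF_1(v)-g_*dF_2(v)$ at the point $F_1q$, and $\partial_\vartheta$ gives the unit rotation about that point. So, for a suitably normalised bi-invariant volume form on $G$,
\[
\Jac\Theta=\det(dF_1-g_*\circ dF_2).
\]
By \eqref{eq:pos}, $\Jac\Theta>0$ almost everywhere.

By Step 2, $\Theta$ is proper. Deform $F_1$ to $P_1$, and $F_2$ to the constant $e$, along geodesics. The first deformation is compactly supported and the second preserves \eqref{eq:half}. So $\Theta$ is properly homotopic to the diffeomorphism $(q,\vartheta)\mapsto s(P_1q)r_\vartheta$, and has degree $1$. By the degree formula for locally Lipschitz maps,
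\begin{equation}\label{eq:deg}
\int_{\Theta^{-1}(O)}\Jac\Theta=\operatorname{vol}(O)
\end{equation}
for every relatively compact open set $O\subset G$.

\medskip
\emph{Step 4: conclusion.} Suppose that $\theta_2(q_0)>\theta_1(q_0)$ for some $q_0\in D$. Choose $B\subset\{\theta_2>\theta_1\}$ such that $P_2(B)$ is a closed hyperbolic disc centred at $P_2q_0$, on which $F_1\circ P_2^{-1}$ is a strict contraction. The function
\[
q\mapsto\dH(F_1q,F_1q_0)-\dH(F_2q,F_2q_0)
\]
is negative on $B\setminus\{q_0\}$, and tends to $+\infty$ at $\partial D$ by Step 2. So it vanishes at some $q_1\notin B$. There is then $g_0\in G$ with $g_0F_2q_0=F_1q_0$ and $g_0F_2q_1=F_1q_1$.

For $g$ in a small neighbourhood $O$ of $g_0$, the contraction $g^{-1}F_1P_2^{-1}$ maps the disc $P_2(B)$ into itself, so it has a fixed point. This says that $O\subset\Theta(B\times\mathbb{S}^1)$. By the area formula, the part of $\Theta^{-1}(O)$ lying over $B$ contributes at least $\operatorname{vol}(O)$ to \eqref{eq:deg}. The remaining part is open, and it is non-empty because it contains a point over $q_1$. So it contributes a positive amount. This contradicts \eqref{eq:deg}.
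\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\varphi:\Sigma_1\to\Sigma_2$ be an isometry. Take $a=X(e,t_a)$ with $t_a\to\infty$, so that $a\to c_K$. Each point of $\Sigma_1$ eventually lies in $D_a$, and $\tau_a\to\tau_1$ at that point. Theorem~\ref{thm:schwarz} gives $\tau_2\circ\varphi\leq\tau_1$. The same argument for $\varphi^{-1}$ gives equality.

By \eqref{eq:speed} and Lemma~\ref{lem:length}, the homeomorphism $p\circ\varphi\circ p^{-1}$ of $\HH^2$ and its inverse preserve lengths. So it is an isometry $I$, and $\varphi$ is the restriction of the global isometry $X(x,t)\mapsto X(Ix,t)$.
\end{proof}

\section{Realisation of metrics}\label{sec:real}

\subsection{Approximation.}

\begin{theorem}[Chowdhury--Hu--Romney--Tsou \cite{CHRT}]\label{thm:CHRT}
A metric $d$ of curvature $\leq K$ on $S$ has finite area (Hausdorff $2$-measure). It is the uniform limit of the distances of smooth Riemannian metrics $g_n$ of curvature $\leq K$, such that $\limsup\operatorname{area}_{g_n}(B)\leq\operatorname{area}_d(B)$ for every compact set $B$.
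\end{theorem}

We may assume that $g_n$ has curvature $<K$. For $K=\pm1$, rescale it slightly. For $K=0$, let $e^{2\phi}g_n$ be the conformal hyperbolic metric, and use $e^{2\epsilon\phi}g_n$ with $\epsilon>0$ small.

Note that uniform convergence of metrics on $S$ implies locally uniform convergence of their lifts to the universal cover $\widetilde S$. It also gives a uniform lower bound on the lengths of non-contractible loops.

\begin{lemma}\label{lem:large}
If $K=1$ and $d$ is large, then $g_n$ is large for $n$ big enough.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $(\widetilde S,g_n)$ contains an isometrically embedded circle of length $l_n\leq2\pi$. This follows from Subsection~\ref{ss:conv} if the space is not $\CAT(1)$. If it is $\CAT(1)$, any closed geodesic of length $\leq 2\pi$ is such a circle. Translate the circles into a fixed compact set.

If $l_n\not\to0$, they subconverge to a closed geodesic of $(\widetilde S,d)$ of length $\leq2\pi$, which is excluded. If $l_n\to0$, the discs they bound shrink to a point along a subsequence, so their areas tend to $0$ by Theorem~\ref{thm:CHRT}. But these areas are $\geq2\pi$ by the Gauss--Bonnet formula.
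\end{proof}

\subsection{Final steps in the Fuchsian case.}

The following is proved in Section~\ref{sec:proper}.

\begin{proposition}\label{prop:proper}
Let $d$ be a metric of curvature $\leq K$ on $S$, large if $K=1$. Let $(\Sigma_n,\Gamma_n)$ be convex Fuchsian surfaces realising metrics $d_n$ which converge uniformly to $d$. Up to global isometries and a subsequence, the surfaces and the representations of $\pi_1S$ converge, and the limit is a convex Fuchsian surface realising $d$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The conditions are necessary by Proposition~\ref{prop:cat}. If they hold, the metrics $g_n$ are realised for $n$ big, by Lemma~\ref{lem:large} and Theorem~\ref{thm:LS}. Then $d$ is realised by Proposition~\ref{prop:proper}. Given two realisations, an isometry of the quotients lifts to an isometry $\Sigma_1\to\Sigma_2$ conjugating $\Gamma_1$ to $\Gamma_2$. By Theorem~\ref{thm:B} it is the restriction of a global isometry.
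\end{proof}

\subsection{Arbitrary $\CAT(-1)$ planes.}

Let $Y$ be a complete $\CAT(-1)$ space homeomorphic to $\R^2$, and fix $q_0\in Y$.

\begin{lemma}\label{lem:close}
For each $n$, the ball $B(q_0,n)$ embeds isometrically in the universal cover of a closed oriented surface of genus $>1$ and curvature $\leq-1$.
\end{lemma}

\begin{proof}
Take a closed broken geodesic, with sides of length $\leq1$, which avoids the closed ball and winds around it. Two geodesic segments meet in a connected set, so its image is a finite graph. Some simple cycle of this graph bounds a closed disc $\Pi$ containing the ball in its interior. A closed, Lipschitz connected subset with trivial first homology of a contractible two-dimensional $\CAT(-1)$ space is $\CAT(-1)$ for its length metric \cite{LyS}. This applies to $\Pi$.

For each side of $\Pi$, of length $l$, take a hyperbolic triangle with sides $l,1,1$. Glue these triangles cyclically into a fan. Slit the fan along each spoke, and sew in a closed hyperbolic surface slit along a unit segment. This adds $2\pi$ to the angles at both ends of the spoke. We obtain a surface $N$ with one boundary component and angles $>2\pi$ at the centre and at every corner. Glue $N$ to $\Pi$.

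The result has curvature $\leq-1$ by Reshetnyak's gluing theorem \cite[II.11.1]{BH}. This is immediate along the sides. At a corner, split $N$ locally into two sectors of angle $>\pi$. Glue the first to $\Pi$ along one side. The remaining boundary is then a geodesic through the corner, and we glue the second sector along it.

Finally, the convex ball lifts to the universal cover by a local isometry. As the target is $\CAT(-1)$, this is an isometric embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Necessity is Proposition~\ref{prop:cat} and uniqueness is Theorem~\ref{thm:B}. For existence, Lemma~\ref{lem:close} and Theorem~\ref{thm:A} give isometric embeddings $\varphi_n:B(q_0,n)\to\Sigma_n$ into convex Fuchsian surfaces of $\Omega_{-1}$. Put $P_n=p\circ\varphi_n$ and $\theta_n=\tau_n\circ\varphi_n\geq0$. We may assume $P_nq_0=e$.

The $\theta_n$ are locally uniformly bounded. Indeed, fix $q\in B(q_0,k)$ and take $a$ below $\Sigma_k$ on the ray of $\varphi_k(q)$. By \eqref{eq:cap} and \eqref{eq:slope}, the cap $D_a$ shrinks to $\varphi_k(q)$ as $a$ tends to this point. So we can arrange that $\overline{D_a}\subset\varphi_k(B(q_0,k))$. Theorem~\ref{thm:schwarz} applied to $\varphi_n\circ\varphi_k^{-1}$ gives $\theta_n\leq\tau_a\circ\varphi_k$ near $q$, for all $n\geq k$.

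By \eqref{eq:slope} the slopes of $\Sigma_n$ are at most $\tanh\tau_n$. So \eqref{eq:speed} gives $|(P_n\circ c)'|\leq\cosh^2(\theta_n)\,|c'|$ along curves, and the $P_n$ are locally uniformly Lipschitz. Also $d_{\Sigma_n}\leq\dH$, so the $P_n$ do not decrease distances. A subsequence converges to a continuous map $P:Y\to\HH^2$ which does not decrease distances. It is injective and proper, hence a homeomorphism. The $1$-Lipschitz functions $\tau_n$ are bounded at $e$, so they subconverge and define a convex surface $\Sigma$.

Lemma~\ref{lem:length}, applied to the images of the geodesic $[q,q']$, gives $d_\Sigma(Pq,Pq')\leq d_Y(q,q')$. Conversely, for any Lipschitz curve $c$ from $Pq$ to $Pq'$,
\[
L(c)=\lim L_n(c)\geq\lim d_{\Sigma_n}(P_nq,P_nq')=d_Y(q,q').
\]
So $\Sigma$ is isometric to $Y$, and in particular it is complete.
\end{proof}

\section{Properness}\label{sec:proper}

We prove Proposition~\ref{prop:proper}, passing to subsequences without comment. Identify $\Sigma_n$ with $(\widetilde S,d_n)$. Let $\rho_n:\pi_1S\to\Gamma_n$ be the representation and $P_n:\widetilde S\to\HH^2$ the equivariant projection. Let $\theta_n=\tau_n\circ P_n$ and $T_n=\max\theta_n$. Let $A_n=\{t\leq\theta_n\}$ be the convex set in the warped product over $\Sigma_n$.

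\subsection{Bounds common to the three space-forms.}

\begin{lemma}\label{lem:upper}
The sequence $T_n$ is bounded from above.
\end{lemma}

\begin{proof}
Choose $R$ such that a hyperbolic disc of radius $R$ has area $>2\pi|\chi(S)|$. Such a disc contains two distinct points of the same $\Gamma_n$-orbit. Centre it at a maximum of $\tau_n$, and suppose $T_n>R$. Since $\tau_n$ is $1$-Lipschitz, the disc has $d_n$-diameter at most $2R/w(T_n-R)$. This quantity therefore bounds the length of a non-contractible loop of $(S,d_n)$, and such lengths are bounded away from $0$.
\end{proof}

\begin{lemma}\label{lem:rep}
Up to conjugation, $\rho_n$ converges to a Fuchsian representation $\rho$. For $K=0$, the functions $\theta_n$ are uniformly bounded from below.
\end{lemma}

\begin{proof}
Projecting the slice $\{t=T_n\}$ onto $A_n$ gives an equivariant $w(T_n)$-Lipschitz map $Q_n:(\widetilde S,d_n)\to\HH^2$. Fix $q_0$ and conjugate so that $Q_nq_0=e$. Then
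\begin{equation}\label{eq:disp}
\dH(e,\rho_n(\gamma)e)\leq w(T_n)\,d_n(q_0,\gamma q_0)
\end{equation}
is bounded for each $\gamma$. So $\rho_n$ converges to some $\rho$. A limit of discrete faithful representations of $\pi_1S$ is discrete and faithful, so $\rho$ is Fuchsian. In particular the surfaces $\HH^2/\Gamma_n$ have bounded diameter, and injectivity radius $\geq\iota>0$.

Hence $T_n-\min\theta_n$ is bounded. Applying \eqref{eq:disp} to some $\gamma\neq1$ bounds $w(T_n)$ away from $0$. For $K=0$ this bounds $T_n$, and so $\theta_n$, from below.
\end{proof}

\subsection{The de Sitter case.}

\begin{lemma}\label{lem:dS}
If $K=1$, then $\min\theta_n$ is bounded away from $0$.
\end{lemma}

\begin{proof}
Suppose that $\min\theta_n=\theta_n(z_n)\to0$, with $z_n\to z$ in $\widetilde S$. We will find a closed geodesic of length $\leq2\pi$ in $(\widetilde S,d)$. By Proposition~\ref{prop:cat}, $u_n=\coth\theta_n$ satisfies $u_n''+u_n\geq0$ along $d_n$-geodesics.

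\medskip
\emph{Step 1: a locally convex set.} The functions $v_n=u_n/u_n(z_n)$ take values in $(0,1]$, and $v_n''\geq-1$ along geodesics. Local geodesics of a surface of curvature $\leq 1$ extend indefinitely \cite[II.5.12]{BH}, so $v_n$ is $2$-Lipschitz. Hence $v_n$ converges uniformly to some $v\geq0$, with $v(z)=1$ and $v''+v\geq0$ along $d$-geodesics. The closed set $Y_0=\{v=0\}$ avoids $z$. It contains every geodesic of length $<\pi$ whose endpoints it contains.

\medskip
\emph{Step 2: points of small slope.} Fix $\epsilon\in(0,1)$ and put $\lambda=1-\epsilon/2$. Call $q\in\widetilde S$ \emph{flat} if $\theta_n(q)\leq\frac14$ and $\tau_n\geq\theta_n(q)-\lambda\,\dH(P_nq,\cdot)$ on $\HH^2$. We claim that there is $\delta\in(0,1]$, depending only on $\epsilon$, such that
\begin{equation}\label{eq:flat}
q\text{ flat and }d_n(q,q')\leq\delta\quad\Longrightarrow\quad\dH(P_nq,P_nq')\leq10\,\theta_n(q).
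\end{equation}

All support planes at $q$ have slope $\leq\lambda$ there. So near $P_nq$ the function $\tau_n$ is $\lambda'$-Lipschitz, with $\lambda'=(1+\lambda)/2$. Along the geodesic $[q,q']$ and near $q$, formula \eqref{eq:speed} gives $|\theta_n'|\leq\kappa\sinh\theta_n$, where $\kappa=\lambda'/\sqrt{1-\lambda'^2}$. Therefore $|u_n'|\leq\kappa u_n$ there. From $u_n''+u_n\geq0$ we get
\[
u_n(s)\geq u_n(q)(\cos s-\kappa\sin s)\geq\tfrac12u_n(q)\qquad\text{for }0\leq s\leq\delta,
\]
if $\delta$ is small enough. Thus $\theta_n\leq3\theta_n(q)$ on $[q,q']$.

In the warped product, go vertically from $(q,\theta_n(q))$ to the level $3\theta_n(q)$, follow $[q,q']$ at that level, and go back down to the graph. This path lies in $\{t\geq\theta_n\}$ and has length $\leq10\,\theta_n(q)$. Projecting it onto $A_n$ proves \eqref{eq:flat}.

\medskip
\emph{Step 3: a good circle.} Let $N$ bound the cardinality of all $\delta$-separated subsets of all the $(S,d_n)$. Choose $R_0<\min(\frac14,\frac\iota2)$ with $\sinh R_0\leq(1+\epsilon)R_0$, and set $R_j=(\epsilon/25)^jR_0$ for $0\leq j\leq N$. We claim that for each $n$ there is $j$ such that $\tau_n\geq(1-\epsilon)R_j$ on the hyperbolic circle of centre $P_nz_n$ and radius $R_j$.

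If not, pick $x_j$ on the $j$-th circle with $\tau_n(x_j)<(1-\epsilon)R_j$. Let $P_nq_j$ minimise $\tau_n+\lambda\,\dH(x_j,\cdot)$. Then $q_j$ is flat, $\theta_n(q_j)\leq R_j$, and $\dH(x_j,P_nq_j)\leq(1-\epsilon)R_j/\lambda\leq\lambda R_j$. Hence
\[
\tfrac12\epsilon R_j\leq\dH(P_nz_n,P_nq_j)\leq2R_j .
\]
These inequalities also hold in $\HH^2/\Gamma_n$, since $2R_0<\iota$. By the choice of $N$, there are $i<j$ such that the images of $q_i$ and $q_j$ in $(S,d_n)$ are at distance $\leq\delta$. Applying \eqref{eq:flat} at $q_j$ gives $\frac12\epsilon R_i\leq12R_j$, which is false. This proves the claim.

\medskip
\emph{Step 4: the closed geodesic.} We may assume that the radius $R=R_j$ does not depend on $n$. The circle defines a loop in $\widetilde S$ which winds once around $z_n$. By \eqref{eq:speed}, its $d_n$-length is at most
\[
\frac{2\pi\sinh R}{\sinh((1-\epsilon)R)}\leq2\pi\,\frac{1+\epsilon}{1-\epsilon}.
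\]
On this loop $v_n\leq\coth((1-\epsilon)R)/u_n(z_n)$, which tends to $0$.

Loops of bounded length winding around $z_n$ stay in a compact set. Indeed, by cocompactness each lies in a translate of a fixed closed topological disc, and this translate must contain $z_n$. So our loops converge to a loop in $Y_0$ which winds once around $z$ and satisfies the same length bound.

By the same compactness, there is a shortest loop in $Y_0$ with non-zero winding number around $z$. As $\epsilon$ was arbitrary, its length is $\leq2\pi$. By Step 1, replacing a short arc of it by a geodesic keeps it in $Y_0$, and this does not change the winding number. So it is a closed geodesic of $(\widetilde S,d)$, contradicting the largeness of $d$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:proper}.}

By Lemmas~\ref{lem:upper}, \ref{lem:rep} and \ref{lem:dS}, the $1$-Lipschitz functions $\tau_n$ take their values in a fixed compact subset of $J_K$. They converge to a $\rho$-invariant function, which defines a convex Fuchsian surface $\Sigma$.

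By \eqref{eq:slope} and the inequality $|y|\geq\min f\circ\tau_n$, the slopes are uniformly bounded away from $1$. So the homeomorphisms $P_n:(\widetilde S,d_n)\to\HH^2$ are uniformly bi-Lipschitz. Moreover $\dH(P_nq_0,e)\leq T_n-\theta_n(q_0)$ is bounded, as one sees by projecting a vertical segment onto $A_n$. Hence $P_n$ converges to a $\rho$-equivariant homeomorphism $P:\widetilde S\to\HH^2$. By Lemma~\ref{lem:length}, $P$ is an isometry from $(\widetilde S,d)$ to $\Sigma$. Thus $(\Sigma,\rho(\pi_1S))$ realises $d$. \qed

\begin{thebibliography}{CHRT}

\bibitem[AB]{AB} S.~Alexander and R.~Bishop. Curvature bounds for warped products of metric spaces. \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem[Ahl]{Ahl} L.~Ahlfors. An extension of Schwarz's lemma. \emph{Trans. Amer. Math. Soc.} 43 (1938).

\bibitem[BBI]{BBI} D.~Burago, Yu.~Burago and S.~Ivanov. \emph{A course in metric geometry}. Amer. Math. Soc., 2001.

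\bibitem[BH]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[Bru]{Bru} L.~Brunswic. Alexandrov theorem for $2+1$ flat radiant spacetimes. Preprint, 2020.

\bibitem[CHRT]{CHRT} S.~Chowdhury, H.~Hu, M.~Romney and A.~Tsou. On $\CAT(\kappa)$ surfaces. arXiv:2309.13533.

\bibitem[Fil]{Fil} F.~Fillastre. Fuchsian polyhedra in Lorentzian space-forms. \emph{Math. Ann.} 350 (2011).

\bibitem[FP]{FP} F.~Fillastre and R.~Prosanov. Polyhedral surfaces in flat $(2+1)$-spacetimes and balanced cellulations on hyperbolic surfaces. arXiv:2312.14266.

\bibitem[FS]{FS} F.~Fillastre and D.~Slutskiy. Embeddings of non-positively curved compact surfaces in flat Lorentzian manifolds. arXiv:1703.07253.

\bibitem[GK]{GK} F.~Gu\'eritaud and F.~Kassel. Maximally stretched laminations on geometrically finite hyperbolic manifolds. \emph{Geom. Topol.} 21 (2017).

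\bibitem[HN]{HN} J.~Hano and K.~Nomizu. On isometric immersions of the hyperbolic plane into the Lorentz--Minkowski space and the Monge--Amp\`ere equation of a certain type. \emph{Math. Ann.} 262 (1983).

\bibitem[HS]{HS} Z.-X.~He and O.~Schramm. Fixed points, Koebe uniformization and circle packings. \emph{Ann. of Math.} 137 (1993).

\bibitem[Lab]{Lab} H.~Labeni. Realizing metrics of curvature $\leq-1$ on closed surfaces in Fuchsian anti-de Sitter manifolds. arXiv:1912.03123.

\bibitem[LLR]{LLR} F.~Luo, Y.~Luo and Z.~Rao. A rigidity theorem for convex sets in hyperbolic 3-space. arXiv:2602.23558.

\bibitem[LS]{LS} F.~Labourie and J.-M.~Schlenker. Surfaces convexes fuchsiennes dans les espaces lorentziens \`a courbure constante. \emph{Math. Ann.} 316 (2000).

\bibitem[LyS]{LyS} A.~Lytchak and S.~Stadler. Curvature bounds of subsets in dimension two. arXiv:2105.00726.

\bibitem[Pog]{Pog} A.~V.~Pogorelov. \emph{Extrinsic geometry of convex surfaces}. Amer. Math. Soc., 1973.

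\bibitem[Pr1]{PrF} R.~Prosanov. Rigidity of compact Fuchsian manifolds with convex boundary. \emph{Int. Math. Res. Not.} (2023).

\bibitem[Pr2]{PrD} R.~Prosanov. Dual metrics on the boundary of strictly polyhedral hyperbolic 3-manifolds. arXiv:2203.16971.

\bibitem[Pr3]{PrA} R.~Prosanov. Polyhedral surfaces in anti-de Sitter $(2+1)$-spacetimes. arXiv:2510.09313.

\bibitem[PSS]{PSS} R.~Prosanov, J.-M.~Schlenker and G.~A.~Smith. On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary. arXiv:2610.05506.

\bibitem[RH]{RH} I.~Rivin and C.~Hodgson. A characterization of compact convex polyhedra in hyperbolic 3-space. \emph{Invent. Math.} 111 (1993).

\bibitem[Sc1]{SchP} J.-M.~Schlenker. Hyperbolic manifolds with polyhedral boundary. arXiv:math/0111136.

\bibitem[Sc2]{SchC} J.-M.~Schlenker. Hyperbolic manifolds with convex boundary. \emph{Invent. Math.} 163 (2006).

\bibitem[Zh]{Zhao} X.~Zhao. Rigidity theorems for the Weyl problem of convex surfaces in hyperbolic 3-space. arXiv:2606.15402.

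\end{thebibliography}

\end{document}
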